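\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\R}{{\bf R}}
\newcommand{\MM}{{\mathcal M}_2}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\st}[1]{\vskip 0.2cm{\bf #1}.}
\newcommand{\pf}{\vskip 0.2cm{\it Proof}. }
\newcommand{\epf}{\hfill$\square$\vskip 0.2cm}

\begin{document}

\title[An eigenvalue of the periodic Dirac operator]{An eigenvalue of the generalized three-dimensional periodic Dirac operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A generalized three-dimensional periodic Dirac operator is constructed that acts on two-component spinors, has $C^\infty$ coefficients and no potential, and possesses an eigenvalue of infinite multiplicity. It is the Dirac operator of a smooth periodic Riemannian metric on $\R^3$ whose conformal class may be arbitrarily close to the flat one. Thus, the absence of eigenvalues, which holds in the plane for bounded measurable leading coefficients, fails in dimension three even for smooth ones.
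\end{abstract}

\maketitle

\section*{Introduction}

We write $\MM$ for the algebra of complex $(2\times2)$-matrices and $\widehat\sigma_1,\widehat\sigma_2,\widehat\sigma_3$ for the Pauli matrices. A smooth periodic real matrix-valued function $h=(h_{jl})$ on $\R^3$ with $\det h>0$ determines the generalized Dirac operator
$$
\widehat{\mathcal D}_h=-i\sum_{j,l=1}^3\widehat\sigma_l\Bigl(h_{jl}\,\frac{\partial}{\partial x_j}+\frac12\,\frac{\partial h_{jl}}{\partial x_j}\Bigr), \eqno(0.1)
$$
which is selfadjoint in $L^2(\R^3;{\bf C}^2)$ on the domain $H^1(\R^3;{\bf C}^2)$. Our main result is as follows.

\st{Theorem 0.1} {\it There exist positive functions $h_1,h_2,h_3\in C^\infty(\R^3)$ with a common period lattice such that, for $h={\rm diag}\,(h_1,h_2,h_3)$, the number $1$ is an eigenvalue of the operator (0.1). It has an eigenfunction bounded by $C\exp(-e^{c|x|})$, $c>0$. The ratios $h_j/h_l$ can be made arbitrarily close to $1$.}
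\vskip 0.2cm

By periodicity, the eigenvalue has infinite multiplicity: it is a flat band, and the spectrum is not absolutely continuous. The four-component operator with mass $m$, whose rows are $(m,\widehat{\mathcal D}_h)$ and $(\widehat{\mathcal D}_h,-m)$, then has the eigenvalues $\pm\sqrt{1+m^2}$.

The Dirac operator of the Riemannian metric $(hh^T)^{-1}$, acting on half-densities, equals $\widehat{\mathcal D}_h+s_h$. Here $s_h$ is a real function, namely, a constant multiple of the Hodge dual of $\sum_l\vartheta^l\wedge d\vartheta^l$, where $(\vartheta^l)$ is the coframe dual to $h$; see [1]. In particular, $s_h=0$ for diagonal $h$. Theorem 0.1 is a special case of a statement about conformal classes. Throughout, a {\it Gevrey function} is one whose derivatives of order $\alpha$ are locally bounded by $C^{|\alpha|+1}\alpha!^{3/2}$.

\st{Theorem 0.2} {\it Let $k$ be a real symmetric matrix-valued Gevrey function on $\R^3$ that has a period lattice $\Gamma_0$ and vanishes on some ball. Suppose that $\R^3$ is spanned by those nonzero vectors $N$ of the reciprocal lattice for which the Fourier coefficient $k_N$, viewed as a bilinear form on $N^\perp$, is not a multiple of the Euclidean form. Then for every sufficiently small $\varepsilon>0$ there is an $L\in{\bf N}$ and a positive $L\Gamma_0$-periodic function $V\in C^\infty(\R^3)$ such that $1$ is an eigenvalue of the Dirac operator of the metric $V^2(I+\varepsilon k)$, with an eigenfunction decaying as in Theorem 0.1.}
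\vskip 0.2cm

To obtain Theorem 0.1, take $k=\chi\,{\rm diag}\,(1,0,-1)$, where $\chi\geq0$ is a nonzero ${\bf Z}^3$-periodic Gevrey function supported close to ${\bf Z}^3$. We do not assert that $V$ is nearly constant; in our construction it has one tall peak in a large period cell.

The absence of eigenvalues for the periodic Schr\"odinger operator goes back to Thomas [2]; the general theory is presented in [3,\,4]. For the Dirac operator with constant leading coefficients and a continuous electric potential, it was proved in all dimensions by Danilov [5]. That result shows that the conclusion of Theorem 0.2 is false for $\varepsilon=0$. Smooth magnetic potentials were included by Birman and Suslina [6] on the basis of Sobolev's work [7]; weaker assumptions can be found in [8].

For variable leading coefficients, general results are available in the plane [9] -- [12]. The closest to our subject is Danilov's theorem [12]: the two-dimensional generalized periodic Dirac operator has no eigenvalues for arbitrary real, uniformly elliptic $L^\infty$ leading coefficients and any $(2\times2)$ potential with zero relative bound. In higher dimensions, absolute continuity was conjectured for scalar second order operators with smooth periodic coefficients [4, Conjecture 6.13]. It was proved by Friedlander [13] under a reflection symmetry, and by Fu and Huang [14] for generic coefficients. Filonov's counterexample [15] has H\"older coefficients and rests on the failure of unique continuation. We do not treat the scalar equation here; Theorem 0.1 refutes the counterpart of that conjecture for the Dirac operator. Smooth examples of flat bands are known for larger systems with matrix potentials, notably for twisted bilayer graphene [16,\,17].

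Superexponentially decaying solutions of nonperiodic equations were built by Meshkov [18] and, with doubly exponential decay on a cylinder, by Krymskii, Logunov, and Pagano [19]. In the periodic case a single coefficient has to serve all cells at once, and this is the main difficulty below. Several of our tools are borrowed. The Gaussian beams and the bracket condition for their existence are due to H\"ormander [20]; the identical vanishing of that bracket defines the limiting Carleman weights studied in [21]. We use Faddeev's Green function in the manner of [22], and a radial zero mode of the kind found by Loss and Yau [23]. Separating interactions by frequency, and keeping part of the error in divergence form, are familiar devices in convex integration [24].

\section{Notation and the main statements}

The real span of $I$ and ${\bf i}_l=-i\widehat\sigma_l$, $l=1,2,3$, is the quaternion algebra $\mathbb H$, and $\MM=\mathbb H\oplus i\mathbb H$. For elements of $\MM$, the words {\it real} and {\it complex conjugate} refer to this decomposition. Let $u\mapsto u^\dagger$ be the complex-linear extension of quaternion conjugation, let $\langle u,v\rangle=\frac12{\rm tr}\,u^\dagger v$, and let $\mathbb H_0$ be the real span of the ${\bf i}_l$.

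After a translation and a dilation, $k=0$ for $|x|\leq4$. Put $g=I+\varepsilon k$, $h=g^{-1/2}$, $A_j=\sum_lh_{jl}{\bf i}_l$, and $A(x,\zeta)=\sum_jA_j(x)\zeta_j$, so that $A(x,\zeta)^2=-\sum g^{jl}\zeta_j\zeta_l$. The operator
$$
D=\widehat{\mathcal D}_h+s_h=\sum_j\bigl(A_j\partial_j+\tfrac12(\partial_jA_j)\bigr)+s_h
$$
acts on $\MM$-valued functions column by column and preserves real functions. For $|x|\leq4$ it equals $D_0=\sum{\bf i}_j\partial_j$. For any scalar function $V$,
$$
\sum_j\partial_j(v^\dagger A_ju)=v^\dagger(D-V)u-((D-V)v)^\dagger u. \eqno(1.1)
$$
If $V>0$, then $\widehat{\mathcal D}_{h/V}+s_{h/V}=V^{-1/2}DV^{-1/2}$. Hence Theorem 0.2 follows from the next statement, the eigenfunction being a column of $V^{1/2}u$.

\st{Theorem 1.1} {\it For small $\varepsilon>0$ there is a lattice $\Gamma=L\Gamma_0$, a positive $\Gamma$-periodic function $V\in C^\infty(\R^3)$, and a nonzero smooth function $u:\R^3\to\mathbb H$ such that $Du=Vu$ and $|u|\leq C\exp(-e^{c|x|})$.}
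\vskip 0.2cm

We seek $u$ as a sum of Gaussian beams lying under a prescribed envelope $e^\Psi$, plus a zero mode at the origin and a small correction. Errors that cannot be removed by changing $u$ are removed by changing $V$. The frequencies of the beams are chosen so that the effect of such a change on the other cells can be absorbed by $u$. This is impossible where $\nabla\Psi(x+m)\approx-\nabla\Psi(x)$ for some $m\in\Gamma$, and there we use (1.1) with $v=u(\cdot+m)$.

Five parameters are fixed in the following order: small $\delta$, small $\varepsilon$, large $\lambda\in{\bf N}+\frac12$, small $r_0$, large $L$. Constants $C,c>0$ depend only on $k,\delta,\varepsilon$; constants $C_*$ may also depend on $\lambda$.

We normalize the Fourier transform by $F=\int e^{i\eta\cdot x}\widehat F(\eta)\,d\eta$ and put
$$
\|F\|=\int|\widehat F|\,d\eta,\qquad \|F\|_{\xi,T}=\int e^{(|\eta-\xi|/T)^{1/2}}|\widehat F|\,d\eta .
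$$
Then $\sup|F|\leq\|F\|$, $\|FG\|\leq\|F\|\,\|G\|$, and $\|FG\|_{\xi+\xi',T}\leq\|F\|_{\xi,T}\|G\|_{\xi',T}$. The integral of $|\widehat F|$ over a set is called the {\it mass} of $F$ on that set. If $b$ is supported in a ball of radius $C\rho$ and $|\partial^\alpha b|\leq M(C/\rho)^{|\alpha|}\alpha!^{3/2}$, then $\|b\|_{0,1/\rho}\leq CM$. All cutoff functions are of this kind, with $M=1$.

With a large number $\tau$ we associate
$$
\kappa=e^{(\ln\tau)^{1/3}},\qquad \omega=e^{-(\ln\tau)^{4/3}},\qquad \Lambda=\tau\kappa^{-300},\qquad \Lambda'=\tau\kappa^{-100}.
$$
We write $X\preceq Y$ if $X\leq C\exp(C(\ln\tau)^{2/3})\,Y$. Thus $\kappa^C\preceq1$ and $\omega(c\Lambda)\preceq\omega(\tau)$, while the factor hidden in $\preceq$ is $\tau^{o(1)}$. A factor $O(e^{-\ln^2\tau})$ is called {\it negligible}. We shall often use the following fact. Up to a negligible remainder, multiplication by $b$ shifts frequencies by $\xi$ with an error of at most $\Lambda$ if $\|b\|_{\xi,\tau^{1/2}}\preceq1$, and of at most $\kappa\Lambda$ if $\|b\|_{\xi,16\Lambda}\preceq1$.

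The function $\Psi$ is constructed in \S\,2, and the beams in \S\,3. An algebraic lemma, a lemma on vector fields, and the analysis near the origin make up \S\,4. In \S\,5 we derive Theorem 1.1 by iterating Theorem 5.1, whose proof occupies \S\,6.

\section{Properties of the weight function}

In this section, the $O$-symbols are uniform in $\varepsilon$. For a function $\psi(x,e)$ on $\R^3\times S^2$ and a unit vector $v\perp e$, put
$$
H_{jl}=\partial_j\partial_l\psi-\tfrac12\sum_ne_n(\partial_jk_{ln}+\partial_lk_{jn}-\partial_nk_{jl}),\qquad q(x,e,v)=H(e,e)+H(v,v).
$$

\st{Lemma 2.1} {\it There is a Gevrey function $\psi$, $\Gamma_0$-periodic in $x$, and a number $q_0>0$ such that $\max_vq(x,e,v)\geq4q_0$ for all $x$ and $e$.}

\pf The mean of $q$ over $v$ is $\frac12(\Delta+\partial_e^2)\psi$ plus a function with zero mean in $x$. Using Fourier series, choose $\psi=\psi^0$ so that this mean vanishes. Let $q^0$ be the resulting function $q$, and let $t(x,e)^2$ be the mean of $(q^0)^2$ over $v$, $t\geq0$. Since $q^0$ is a pure second harmonic in $v$, we have $\max_vq^0\geq t$.

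Suppose $t(\cdot,e)\equiv0$ for some $e$. Then $H=-H(e,e)I$ on $e^\perp$, that is,
$$
H-He\otimes e-e\otimes He=-H(e,e)I .
$$
The field $He=\nabla(\partial_e\psi^0-\frac12k(e,e))$ is a gradient. Taking the $N$th Fourier coefficient and restricting to $N^\perp$, we see that $(N\cdot e)k_N$ is a multiple of the Euclidean form on $N^\perp$ for every $N\neq0$. This contradicts the assumption on $k$.

Thus the mean $T(e)$ of $t^2$ over $x$ is positive. Solve $\frac12(\Delta+\partial_e^2)\psi^1=1-t^2/T$ and put $\psi=\psi^0+\beta\psi^1$. Where $t^2\leq T/2$, the mean of $q$ over $v$ is at least $\beta/2$. Elsewhere $\max_vq\geq(T/2)^{1/2}-O(\beta)$. It remains to take $\beta>0$ small. \epf

Let $r=|x|$ and $e(x)=-x/r$. Put $\tau(x)=\lambda r^{-2}e^{\varepsilon^2r}$ for $r\geq3/2$, and extend $\tau$ continuously by a constant to $r\leq3/2$. The quantities $\kappa,\omega,\Lambda,\Lambda'$ at a point are those associated with $\tau$ at that point. Choose $\phi(r)$ such that $\phi'/\lambda$ is a Gevrey function independent of $\lambda$, $\phi'=-\tau$ for $r\geq3/2$, $\phi'=-\lambda/r$ for $r\leq1$, and $r\phi'$ is nondecreasing for $r\leq3$. For $r\geq r_0$ we define
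$$
\Psi(x)=\phi(r)+\varepsilon\vartheta(r)\tau(x)\psi(x,e(x)),
$$
where the cutoff $\vartheta$ vanishes for $r\leq3$ and equals $1$ for $r\geq4$. For $r\leq r_0$ we put $\Psi=\phi(r_0n_0(x/r_0))$, where $n_0(z)$ is a fixed positive Gevrey function equal to $|z|$ for $|z|\geq1$. The additive constant is fixed by $\Psi(0)=0$. We denote
$$
p=\nabla\Psi,\qquad P=e^{-\Psi}De^{\Psi}.
$$

Clearly $\tau\geq c\lambda$, the function $\ln\tau$ is Lipschitz, and $p/\tau(y)$ obeys uniform Gevrey bounds near each point $y$ with $|y|\geq3/2$. Also,
$$
\#\{m\in\Gamma:\tau(x+m)\leq T\}\leq C\ln^3T. \eqno(2.1)
$$
We take $L$ so large that
$$
\kappa(x+m)\geq r_0^{-10}\qquad\text{for }|x|\leq5,\ m\in\Gamma\setminus\{0\}. \eqno(2.2)
$$

For $|y|\geq3/2$ we have $p(y)=\tau(e(y)+O(\varepsilon))$. The set
$$
\Sigma(y)=\{\xi\in\R^3:A(y,p(y)+i\xi)^2=0\}
$$
is, in the metric $g(y)$, the circle of radius $|p|$ orthogonal to $p$, and
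$$
|A(y,p+i\eta)^2|\geq c(\tau+|\eta|)\dist(\eta,\Sigma(y)). \eqno(2.3)
$$
Let $v(\xi)$ be the normalized projection of $\xi$ to $e(y)^\perp$, and let
$$
\Sigma^-_j(y)=\{\xi\in\Sigma(y):q(y,e(y),v(\xi))\leq jq_0\},\qquad j=1,2.
$$
We call $\xi\in\Sigma(y)$ {\it favorable} if the trace of the Riemannian Hessian of $\Psi$ at $y$ over the plane spanned by $p$ and $\xi$ is at least $\varepsilon q_0\tau/2$.

\st{Lemma 2.2} {\it All points of $\Sigma(y)\setminus\Sigma_1^-(y)$ are favorable. If $3/2\leq|y|\leq4$, then all points of $\Sigma(y)$ are favorable.}

\pf We have $\nabla^2\phi=O(\tau(r^{-1}+\varepsilon^2))$, and the Euclidean trace of $\nabla^2\phi$ over a plane containing $e$ is $\phi''+\phi'/r=\tau(r^{-1}-\varepsilon^2)$. A derivative falling on $\vartheta$, $\tau$, or $e(x)$ gains a factor $O(r^{-1}+\varepsilon^2)$. Hence the Riemannian Hessian is $\nabla^2\phi+\varepsilon\tau H+O(\tau(\varepsilon r^{-1}+\varepsilon^2))$, and the trace in question is
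$$
\tau\bigl(r^{-1}+\varepsilon q(y,e,v(\xi))+O(\varepsilon r^{-1}+\varepsilon^2)\bigr).
$$
Both claims follow for small $\varepsilon$. \epf

\section{Gaussian beams and the choice of their frequencies}

Let $\cY$ be a maximal subset of $\{|y|\geq2\}$ in which $|y-y'|\geq\min(\tau(y)^{-1/2},\tau(y')^{-1/2})$ for $y\neq y'$. Choose cutoffs $\chi_y$, $y\in\cY$, supported in the balls $B(y,3\tau^{-1/2})$ and satisfying $\sum\chi_y=1$ for $|x|\geq2$. Let $\chi'_y=1$ on ${\rm supp}\,\chi_y$, and $\chi''_y=1$ on ${\rm supp}\,\chi'_y$, both being supported in $B(y,7\tau^{-1/2})$. Put $\rho=\kappa\tau^{-1/2}$. Let $\chi_y^\circ$ equal $1$ on $B(y,\rho/2)$ and vanish outside $B(y,\rho)$, and let $\chi_y^*$ be a similar cutoff of twice the size. For a scalar function $V$, put
$$
\nu_y(V)=\|\chi_y^*V\|_{0,\Lambda}+\|\chi_y^*\nabla V\|_{0,\Lambda}.
$$

\st{Lemma 3.1} {\it Let $y\in\cY$, let $\xi\in\Sigma(y)$ be favorable, and let $\zeta=p(y)+i\xi$. There is a quadratic polynomial $S$ with $S(y)=\Psi(y)$, $\nabla S(y)=\zeta$, $|\nabla^2S|\leq C\tau$ such that $\gamma=e^{S-\Psi}$ satisfies $\|\chi_y^\circ\gamma\|_{\xi,\tau^{1/2}}+\|\chi''_y/\gamma\|_{-\xi,\tau^{1/2}}\leq C$, and the following is true.

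{\rm(a)} Let $\theta\in\MM$, $|\theta|=1$, $A(y,\zeta)\theta=0$. To each $V$ with $\nu_y(V)\leq\kappa$ one can assign a function $U(V)$ supported in $B(y,\rho)$ so that
$$
\|U(V)-\chi_y^\circ\gamma\theta\|_{\xi,4\Lambda}\preceq\tau^{-1/2},\qquad
\|U(V)-U(\widetilde V)\|_{\xi,4\Lambda}\preceq\tau^{-1}\nu_y(V-\widetilde V).
$$
In the same norm, $(P-V)U(V)$ is negligible, and so is its Lipschitz constant with respect to $\nu_y$.

{\rm(b)} If ${\rm supp}\,\widehat F\subset B(\xi,3\Lambda)$, then there is a function $w$ supported in $B(y,\rho)$ such that $\|w\|_{\xi,4\Lambda}\preceq\tau^{-1/2}\|F\|$ and $\|Pw-\chi'_yF\|/\|F\|$ is negligible.}

\pf Subtract a multiple of $g$ from the Riemannian Hessian of $\Psi$ at $y$ so that the trace over the plane of $p$ and $\xi$ becomes zero. The factor is at least $c\tau$. In orthonormal coordinates whose first two axes point along $p$ and $\xi$, the resulting form is the real part of a form
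$$
\alpha_1(z_1+iz_2)^2+\alpha_2(z_1+iz_2)z_3+\alpha_3z_3^2,
$$
which annihilates $\zeta$. Take the latter as the Riemannian Hessian of $S$ at $y$. Then, on $B(y,2\rho)$,
$$
\Bigl|\sum g^{jl}\partial_jS\,\partial_lS\Bigr|\leq C\tau^2|x-y|^2,\qquad |\gamma|\leq Ce^{-c\tau|x-y|^2}.
$$
The function $\gamma$ is a modulated Gaussian times the exponential of a Gevrey function of size $C\tau\rho^3$, which gives the stated bounds for $\gamma$.

Since $(D-V)(D+V)=D^2+A(x,\nabla V)-V^2$, we can write
$$
-e^{-S}(D-V)(D+V)e^S=Q_0+Q,\qquad Q_0=\sum g^{jl}(y)(\partial_j+2\zeta_j)\partial_l .
$$
The coefficients of $\chi_y^*Q$ of orders $2$, $1$, $0$ have $\|\cdot\|_{0,\Lambda}$-norms at most $C\rho$, $C\tau\rho$, $C\tau^2\rho^2$. The inverse distance to a circle is locally integrable in $\R^3$. Therefore, by (2.3), the operator $R=Q_0^{-1}\chi_y^*$, where $Q_0^{-1}$ is the Fourier multiplier, has norm at most $C\rho/\tau$ with respect to $\|\cdot\|_{0,\Lambda}$. Let $\Pi$ be the restriction to frequencies $|\eta|\leq\kappa\Lambda$. The norm of $\chi_y^*Q\Pi R$ is at most $C(\rho^2\kappa\Lambda+\tau\rho^3)\leq1/2$.

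Given $\beta_0$, solve $\beta+\chi_y^*Q\Pi R\beta=\beta_0$ and put $v=R\beta$. Then
$$
(Q_0+Q)v=\beta_0+Q(1-\Pi)v\quad\text{on }B(y,\rho),\qquad \|v\|_{0,\Lambda}\preceq\tau^{-3/2}\|\beta_0\|_{0,\Lambda}.
$$
The term $\chi_y^*Q(1-\Pi)v$ is negligible in $\|\cdot\|_{0,4\Lambda}$ relative to $\|\beta_0\|_{0,\Lambda}$. Products of $\gamma$ with derivatives of $\chi_y^\circ$ are negligible in $\|\cdot\|_{\xi,4\Lambda}$, since they carry the factor $e^{-c\kappa^2}$.

For (b), take $V=0$, $\beta_0=\chi'_yF/\gamma$, and $w=-e^{-\Psi}D(\chi_y^\circ e^Sv)$. For (a), note that the kernel of $A(y,\zeta)$ equals its range. Write $\theta=A(y,\zeta)b$ with $|b|\leq C/\tau$, and take
$$
\beta_0=-\chi_y^*Qb,\qquad U(V)=e^{-\Psi}(D+V)\bigl(\chi_y^\circ e^S(b+v)\bigr).
$$
Here $\|\beta_0\|_{0,\Lambda}\preceq1$, which yields the first estimate and the bound for $(P-V)U(V)$. Replacing $V$ by $\widetilde V$ changes only the zero order term of $Q$, and so it changes $\beta$ by an amount $\preceq\tau^{-1}\nu_y(V-\widetilde V)$. This proves the Lipschitz bounds. \epf

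Next we specify where the frequencies may lie. By Lemma 2.1, every unit circle $\{v\perp e\}$ contains an arc of a fixed length on which $q(x,e,v)\geq3q_0$. The polynomial $v_1^6+v_2^2$ is not constant on any great circle, so its oscillation on arcs of that length is bounded below. Hence, for a large $M$, each such arc contains a subarc of a fixed length in each of the six disjoint, closed, centrally symmetric sets
$$
\{v\in S^2:M(v_1^6+v_2^2)\in[n,n+\tfrac12]+6{\bf Z}\},\qquad n=1,\dots,6.
$$
Match these sets with the six caps $\{\pm e_j\geq1/2\}$ covering $S^2$. For $y\in\cY$, pick a cap containing $e(y)$. In the corresponding subarc choose three arcs whose lengths and mutual distances are bounded below, and let $\Sigma_1(y),\Sigma_2(y),\Sigma_3(y)\subset\Sigma(y)$ be their preimages under $\xi\mapsto v(\xi)$.

Nearly antipodal points never belong to the same cap, and $q$ is uniformly continuous. Therefore the following holds if $\delta$, and then $\varepsilon$, are small. Let $y,y'\in\cY$, $\dist(y'-y,\Gamma)\leq\delta$, $\xi\in\bigcup\Sigma_j(y)$, $\xi'\in\bigcup\Sigma_j(y')$, and $\tau=\tau(y)$. Then
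$$
|p(y')-p(y)|\leq4\delta\tau\ \Longrightarrow\ \dist(\pm\xi',\Sigma_2^-(y))\geq4\delta\tau, \eqno(3.1)
$$
$$
|p(y')+p(y)|\leq4\delta\tau\ \Longrightarrow\ |\xi\pm\xi'|\geq4\delta\tau. \eqno(3.2)
$$
Put $K=100/\delta$.

For each $y\in\cY$ and each {\it type} $(j,l)\in\{1,2,3\}\times\{1,2\}$ we introduce 60 {\it beams}. Such a beam $a$ has center $y_a=y$, a frequency $\xi_a\in\Sigma_j(y)$, and the covector $\zeta_a=p(y)+i\xi_a$. Its polarization $\theta_a$ is the matrix whose $l$th column is a unit vector in $\ker A(y,\zeta_a)$ and whose other column is zero. Lemma 3.1 provides $\gamma_a$, $G_a=\chi_y^\circ\gamma_a\theta_a$, and $U_a(V)$. Together with $a$ we include the conjugate beam $\bar a$, with frequency $-\xi_a$ and complex conjugate data. Thus $G=\sum_aG_a$ is real.

Let $\cN_j(y,m)$ be the set of beams $c$ for which
$$
(2K)^{-1}\leq\tau(y_c)/\tau\leq2K,\qquad|y_c-y-m|\leq\kappa^j\tau^{-1/2},\qquad\tau=\tau(y),
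$$
and let $\cN_j(y)=\bigcup_{m\in\Gamma}\cN_j(y,m)$. For $j\leq5$ this union is disjoint, and $\#\cN_j(y)\leq\kappa^{3j+1}$ by (2.1).

\st{Lemma 3.2} {\it The frequencies can be chosen so that the following holds for every $y\in\cY$.

{\rm(i)} If four beams in $\cN_5(y)$, not necessarily distinct, do not split into two conjugate pairs, then the sum of their frequencies has length at least $\kappa\Lambda'$. In particular, frequencies of distinct beams differ by at least $\kappa\Lambda'/2$.

{\rm(ii)} If $c\in\cN_5(y,m)$ and $|p(y)\pm p(y+m)|>\delta\tau$ for both signs, then $\dist(\xi_c,\Sigma(y))\geq\Lambda'$.

{\rm(iii)} Let $\tau/2\leq|\xi|\leq2\tau$, and let $|\xi-\xi_c|\geq\Lambda'/8$ for all $c\in\cN_3(y)$. Then for each type there is a beam $a$ of that type, centered at $y$, such that
$$
\dist(\xi-\xi_a+\xi_c,\Sigma(y+m))\geq\kappa^6\Lambda
$$
for all $c\in\cN_3(y)\setminus\{a\}$ and all $m\in\Gamma$ with $(2K)^{-1}\leq\tau(y+m)/\tau\leq2K$.}

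\pf Choose the frequencies of the original beams independently, each uniformly among $\lceil\tau\rceil$ equally spaced points of its arc. For a quadruple as in (i), some independent variable enters the sum with a nonzero coefficient. So (i) fails with probability at most $C\kappa^{64}\kappa^{-99}$.

A real trigonometric polynomial of degree at most one that has a coefficient of modulus at least $M$ is bounded by $t$ only on at most two arcs, of total length at most $C(t/M)^{1/2}$. We apply this to the two equations defining a circle $\Sigma$, using the scalar product $g(y)$. In (ii), one of the functions $|\xi_c|^2-|p(y)|^2$ and $\xi_c\cdot p(y)$ has a coefficient of size $c\tau^2$; the error caused by $y_c\neq y+m$ is $\preceq\tau^{3/2}$. So (ii) fails with probability at most $C\kappa^{16}\kappa^{-50}$.

Now let $\Lambda'/10\leq|z|\leq C\tau$, $n\in\{1,2\}$, and $p'=p(y+m)$. One of the functions $|z-n\xi_a|^2-|p'|^2$ and $(z-n\xi_a)\cdot p'$ has a coefficient of size at least $c\tau\Lambda'$. Indeed, the first does unless $z$ is nearly parallel to $p(y)$. In that case the constant term of the second does if the lines of $p(y)$ and $p'$ form an angle of at most $\pi/4$, and its oscillating term does otherwise. Consequently,
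$$
{\bf P}\{\dist(z-n\xi_a,\Sigma(y+m))\leq2\kappa^6\Lambda\}\leq C\kappa^{-97}. \eqno(3.3)
$$
If (iii) fails, replace $\xi$ by the nearest of the $C\kappa^{900}$ points of a $\Lambda$-net. Each of the 60 beams $a$ of some type has an offending pair $(c(a),m(a))$. A graph with at most one outgoing edge at each vertex is three-colorable. Hence we can select 20 of these beams so that, for a selected $a$, the beam $c(a)$ is neither another selected beam nor the conjugate of another one. Condition on all other frequencies. The 20 events become independent, and (3.3) applies to each of them, with $(z,n)=(\xi,2)$ if $c(a)=\bar a$, and with $(z,n)=(\xi+\xi_{c(a)},1)$ otherwise. So (iii) fails with probability at most $C\kappa^{900}(\kappa^{11}\kappa^{-97})^{20}$.

Thus the event ${\mathcal B}_y$ that something fails at $y$ has probability at most $C\kappa^{-34}$. It shares variables with at most $\kappa^{16}$ other such events, and for these the values of $\kappa$ are comparable. The Lov\'asz local lemma [25, Lemma 5.1.1] says that finitely many events can be avoided simultaneously if ${\bf P}({\mathcal B}_y)\leq x_y\prod(1-x_{y'})$ for some $x_y\in(0,1)$, the product being taken over the events that share variables with ${\mathcal B}_y$. This holds with $x_y=\kappa(y)^{-20}$. Each variable takes finitely many values, so by compactness all the events can be avoided. \epf

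\section{Auxiliary statements}

The polarizations of four beams with a common center and of the four types $(j,l)$, $j\leq2$, form a basis in $\MM$. We denote by $\theta_a^\vee$ the dual basis with respect to $\langle\cdot,\cdot\rangle$; it is uniformly bounded. Define $\Theta:\MM\otimes\MM\to\MM$ by $\Theta(u\otimes v)=v^\dagger u$.

\st{Lemma 4.1} {\it Let $c$ run through six beams with center $y$, one of each type. If $\delta$ is small, $N\in{\bf C}^3$, $|N|\leq4\delta\tau$, $Y\in\MM^3$, and $\Theta M=N\cdot Y$, then the system
$$
\sum_c\theta_c^\dagger A_j(y)t_c=Y_j\quad(j=1,2,3),\qquad \sum_cA(y,N-\zeta_c)t_c\otimes\theta_c=M
$$
has a unique solution $t_c\in\MM$, and $|t_c|\leq C(|Y|+|M|/\tau)$.}

\pf Since $\theta_c^\dagger A(y,\zeta_c)=0$, the left-hand sides always satisfy the relation $\Theta M=N\cdot Y$. Both the unknowns and the admissible data form spaces of dimension 24. By homogeneity and compactness, it suffices to prove injectivity for $N=0$; the resulting bound on $\delta$ does not depend on $\varepsilon$.

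The homogeneous system splits according to the columns of $\theta_c$ and $t_c$. Each part involves unknowns $t_1,t_2,t_3\in{\bf C}^2$ and three pairwise nonparallel kernel vectors $n_1,n_2,n_3\in{\bf C}^2$. The vector $A(y,\zeta_j)t$ is a nonzero multiple of $\det(n_j,t)\,n_j$, and the tensors $n_j\otimes n_j$ are independent. So the second equation gives $t_j=\alpha_jn_j$. The first says that the symmetric part of $\sum t_j\otimes n_j$ vanishes, whence $\alpha_j=0$. \epf

Put $\varrho(y)=\min(1,|y|+r_0)$. The {\it local norm} $[F]=[F]_y$ is $\|\chi F\|$, where $\chi$ is a standard cutoff of radius $\varrho\tau^{-1/2}$ centered at $y$.

For $m\in\Gamma\setminus\{0\}$, a prime on a function other than a cutoff denotes the translate $F'=F(\cdot+m)$. Put
$$
\Phi=\Psi+\Psi',\quad \partial X=e^{-\Phi}{\rm div}\,(e^\Phi X),\quad \tau_+=\max(\tau,\tau'),\quad\tau_-=\min(\tau,\tau').
$$
For the $\MM^3$-valued fields $X$ and for $\partial X$, local norms are taken at the scale $\tau_+^{-1/2}$, and $\kappa,\Lambda,\preceq$ refer to $\tau_+$. By (2.2), near the points $0$ and $-m$ the sign $\preceq$ then absorbs all factors $C_*r_0^{-C}$. Let $[X]^0_y$ be the mass of $\chi X$ on $\{|\eta|\leq\kappa^2\Lambda\}$ if $|\nabla\Phi(y)|\leq\delta\tau_+/2$, and zero otherwise.

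\st{Lemma 4.2} {\it {\rm(a)} For every $X$ there is a field $\widetilde X$ with $\partial\widetilde X=\partial X$ and
$$
[\widetilde X]\preceq\tau_+^{-1}\bigl([\partial X]+[X]\bigr)+[X]^0,
$$
where the right-hand side is maximized over points within a distance $C\tau_+^{-1/2}$.

{\rm(b)} Let $X$ be supported in $B(y,2\kappa\tau_+^{-1/2})$, and let $|\nabla\Phi(y)+i\xi|\geq c\tau_+$. Then there is a field $\widetilde X$ supported in the same ball such that $\partial\widetilde X=\partial X$ and
$$
\|\widetilde X\|_{\xi,16\Lambda}\preceq\tau_+^{-1}\|\partial X\|_{\xi,8\Lambda}+e^{-\ln^2\tau_+}\|X\|_{\xi,8\Lambda}.
$$}

\pf Adding $(\nabla+\nabla\Phi)\times Z$ to $X$ does not change $\partial X$. We use the identity
$$
Y+N\times(\beta\times Y)=\beta\,(N\cdot Y),\qquad\beta=\overline N/|N|^2. \eqno(4.1)
$$

(a) Take a partition of unity at the scale $\tau_+^{-1/2}$. For an element $\chi$ with center $y$, let $N=\nabla\Phi(y)+i\eta$. Put $\widehat Z=\beta\times\widehat{\chi X}$ where $|N|\geq\Lambda$, and $\widehat Z=0$ elsewhere. Add to $X$ all the fields $(\nabla+\nabla\Phi)\times(\chi'Z)$, where $\chi'=1$ on ${\rm supp}\,\chi$. The functions $\nabla\chi$, $\nabla\chi'$, and $\chi'(\nabla\Phi-\nabla\Phi(y))$ have norms $\preceq\tau_+^{1/2}$. By (4.1), the result consists of three parts:

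1) the contribution of the frequencies with $|N|<\Lambda$, which is $\preceq[X]^0$;

2) a term $\preceq\tau_+^{-1}[\partial X]$;

3) a term $\preceq\tau_+^{-1/2}[X]$, obtained from $X$ by operations that move frequencies by at most $C\Lambda$, up to a negligible remainder.

A second application of the same procedure gives the claim.

(b) Let $N=\nabla\Phi(y)+i\xi$ and $\nabla_1=\nabla+\nabla\Phi-N$. By (4.1),
$$
X+(\nabla+\nabla\Phi)\times(\beta\times X)=\beta\,\partial X+{\mathcal E}X,\qquad{\mathcal E}X=\nabla_1\times(\beta\times X)-\beta\,\nabla_1\cdot X .
$$
After $n$ repetitions we obtain $\widetilde X=\sum_{j<n}{\mathcal E}^j(\beta\,\partial X)+{\mathcal E}^nX$. Passing from $8\Lambda$ to $16\Lambda$ in $j$ equal steps shows that ${\mathcal E}^j$ has norm at most $(Cj^2\Lambda/\tau_+)^j$. Take $n=\lceil\ln^2\tau_+\rceil$. \epf

\st{Lemma 4.3} {\it There exist a radial Gevrey function $W$, positive for $|z|<1$ and zero elsewhere, a nonzero real solution $u_0=O(|z|^{-\lambda-2})$ of $D_0u_0=Wu_0$, and a finite-dimensional space $\mathcal W$ of real scalar Gevrey functions supported in $\{|z|\leq1/2\}$ with the following property. For each real $f\in L^2$ supported in $\{|z|\leq4\}$, the equation
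$$
(D_0-W)w=f+Bu_0+Wu_0b
$$
has a solution $B\in\mathcal W$, $b\in\mathbb H_0$, $w\in H^1(\R^3;\mathbb H)$ with $w=O(|z|^{-\lambda-2})$, depending linearly and boundedly on $f$.}

\pf Let ${\mathcal P}_\ell$ be the space of $\mathbb H$-valued homogeneous polynomials of degree $\ell$ annihilated by $D_0$, and let $\hat z=\sum{\bf i}_jz_j/|z|$. We recall (see [26]) that ${\mathcal P}_\ell$ has dimension $\ell+1$ as a right $\mathbb H$-module, that
$$
L^2(S^2;\mathbb H)=\bigoplus_{\ell\geq0}({\mathcal P}_\ell\oplus\hat z{\mathcal P}_\ell),
$$
and that $D_0=r^{-1}\hat z(r\partial_r-{\mathcal A})$, where ${\mathcal A}$ equals $\ell$ on ${\mathcal P}_\ell$ and $-\ell-2$ on $\hat z{\mathcal P}_\ell$. An example is $(z_1-{\bf i}_3z_2)^\ell\in{\mathcal P}_\ell$, of modulus $(z_1^2+z_2^2)^{\ell/2}$.

First we find $n>\lambda$ and $\fp_0\in{\mathcal P}_n$ such that
$$
\fp\in{\mathcal P}_\ell,\ \ \ell\leq\lambda,\ \ \langle\fp_0,\fp\rangle\equiv0\ \Longrightarrow\ \fp=0. \eqno(4.2)
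$$
Choose $z^j\in S^2$ and $b_j\in\mathbb H$ so that the functionals $\langle b_j,\fp(z^j)\rangle$ form a basis in the dual of $\bigoplus_{\ell\leq\lambda}{\mathcal P}_\ell$. This condition is open, so the $z^j$ may be taken pairwise nonparallel. Rotating the above example and multiplying on the right by a constant, we obtain an element of ${\mathcal P}_n$ that equals $b_j$ at $z^j$ and tends to zero at the other chosen points as $n\to\infty$. For large $n$, the sum $\fp_0$ of these elements satisfies (4.2).

Next we show that
$$
\fp\in{\mathcal P}_n,\ \ \langle\fp_0,\fp\rangle\equiv0\ \Longrightarrow\ \fp\in\fp_0\mathbb H_0. \eqno(4.3)
$$
Complete $\fp_0$ to a basis $\fp_0,\dots,\fp_n$ over $\mathbb H$. The map $T\mapsto\sum\fp_jT_{jl}\fp_l^\dagger$ takes quaternionic Hermitian matrices to real scalar forms of degree $2n$. Both spaces have dimension $(n+1)(2n+1)$. The image is rotation invariant and contains $(z_1^2+z_2^2)^n$. For $j\leq n$, the integral $I_n$ of $(1-t^2)^n$ against the Legendre polynomial of degree $2j$ is nonzero: we have $I_j\neq0$, and Legendre's equation gives
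$$
\bigl(2n(2n+1)-2j(2j+1)\bigr)I_n=4n^2I_{n-1}.
$$
So the image contains all even spherical harmonics of degree at most $2n$, and the map is bijective. Since $2\langle\fp_0,\fp\rangle=\fp\fp_0^\dagger+\fp_0\fp^\dagger$, this proves (4.3).

For radial $W$, the regular solutions of $D_0v=Wv$ in the $\ell$th sector are $(\alpha(r)+\beta(r)\hat z)\fp(z/r)$, $\fp\in{\mathcal P}_\ell$, where
$$
\alpha'-\ell\alpha/r=W\beta,\qquad\beta'+(\ell+2)\beta/r=-W\alpha,\qquad\alpha\sim r^\ell,\ \ \beta=O(r^{\ell+1}).
$$
They decay at infinity exactly when $\alpha(1)=0$, and then they are $O(r^{-\ell-2})$. The angle $\varphi_\ell$ defined by $\tan\varphi_\ell=-\beta/\alpha$, $\varphi_\ell(0)=0$, satisfies
$$
\varphi_\ell'=W-(\ell+1)r^{-1}\sin2\varphi_\ell .
$$
Multiplying $W$ by a constant, we achieve $\varphi_n(1)=\pi/2$. Decay is impossible for $\ell+1>\max W$. The gradient of $\varphi_\ell(1)$ with respect to $W$ is a positive multiple of $r^2(\alpha^2+\beta^2)$. These gradients vanish to different orders at $0$, so they are independent. Hence a small perturbation of $W$ inside $\{0<r<1/2\}$ leaves $n$ as the only decaying sector. Let $u_0$ correspond to $\fp_0$.

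The operator $D_0-W:\dot H^1\to L^2$ is Fredholm, and its cokernel consists of the regular solutions of sector $n$. If the right-hand side is supported in $\{|z|\leq4\}$ and is also orthogonal to the regular solutions with $\ell\leq\lambda$, then by (1.1) the terms $r^{-\ell-2}\hat z\fp$ with $\ell\leq\lambda$ are absent from the expansion of $w$ at infinity.

Let $\mathcal Z$ be the real span of all these solutions. It remains to check that the functionals $\int B\langle u_0,v\rangle$ and $\int W\langle u_0b,v\rangle$ span the dual of $\mathcal Z$, where $B$ is any Gevrey function supported in $\{|z|\leq1/2\}$; finitely many $B$ will then suffice. If they all vanish at $v\in\mathcal Z$, then $\langle u_0,v\rangle\equiv0$ near $0$. Applying (4.2) to the lowest Taylor term of $v$, we see that $v$ belongs to sector $n$. By (4.3), $v=u_0b$ with $b\in\mathbb H_0$, and the second family of functionals gives $b=0$. \epf

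Let $\chi$ be a cutoff that equals $1$ for $|x|\leq1/2$ and $0$ for $|x|\geq1$. Put
$$
W_0=r_0^{-1}W(x/r_0),\qquad U_0=r_0^{-1/2}e^{-\Psi}\chi u_0(x/r_0),\qquad V_B=r_0^{-1/2}B(x/r_0).
$$
For $|x|\leq1$, the function $e^\Psi$ is comparable to $(r_0/\varrho)^\lambda$ up to a factor $C_*$. Therefore
$$
[U_0]\leq C_*r_0^{-1/2}(r_0/\varrho)^2,\qquad\varrho\,[U_0]+\varrho\,[(P-W_0)U_0]\leq C_*r_0^{1/2}. \eqno(4.4)
$$

\st{Lemma 4.4} {\it Let $F$ be real and supported in $\{|x|\leq2\}$, and let $\varrho[F]\leq1$. There exist $B\in\mathcal W$, $b\in\mathbb H_0$, and a real function $w$ supported in $\{|x|\leq3\}$ such that
$$
(P-W_0)w-V_BU_0=F+r_0^{1/2}W_0U_0b+\widetilde F .
$$
Here $|B|\leq C_*$, $[w]\leq\lambda^C+C_*r_0/\varrho$, and $\widetilde F$ is supported in $\{1/2\leq|x|\leq3\}$ and satisfies $[\widetilde F]\leq e^{-c\lambda}$.}

\pf Let $f_1$ be $e^\Psi F$ times a cutoff that vanishes for $r\leq2r_0$ and equals $1$ for $r\geq4r_0$. In the variable $t=\ln r$, the equation $D_0v=f_1$ reads $(\partial_t-{\mathcal A})v=-r\hat xf_1$, and $\varphi(t)=\phi(e^t)$ is convex for $r\leq3$. On the eigenspace ${\mathcal A}=\alpha$ we use the kernel $1_{t>s}e^{\alpha(t-s)}$ if $\alpha\leq\varphi'(s)$, and $-1_{t<s}e^{\alpha(t-s)}$ otherwise. It is bounded by
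$$
e^{\varphi'(s)(t-s)}\leq e^{\varphi(t)-\varphi(s)} .
$$
For $s\leq0$ there is an additional factor $e^{-|t-s|/2}$, because $\lambda$ is a half-integer. For $5/2\leq e^t\leq3$ and $e^s\leq2$, strict convexity gives an additional factor $e^{-c\lambda}$.

So the quadratic means of $e^{-\Psi}v$ over spheres are bounded for $r_0\leq r\leq3$, and they are exponentially small for $r\geq5/2$. Interior elliptic estimates on dyadic annuli convert these bounds into bounds for local norms at the cost of $\lambda^C$; here we use the fact that the $H^2$-norm dominates $\|\cdot\|$.

Cut $v$ off inside $\{5/2<r<3\}$ and inside $\{r_0<r<2r_0\}$. The outer cutoff contributes to $\widetilde F$. What remains of the source is supported in $\{r\leq4r_0\}$ and has norm at most $C_*/r_0$. We remove it by Lemma 4.3 in the variable $z=x/r_0$, and multiply that solution by $\chi$. This adds at most $C_*r_0/\varrho$ to $[w]$ and at most $C_*r_0$ to $[\widetilde F]$. \epf

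\section{Proof of Theorem 1.1}

A {\it state} $Z=(B,(V_y)_{y\in\cY},w)$ consists of an element $B\in\mathcal W$, real scalar functions $V_y$ supported in $B(y,7\tau^{-1/2})$, and a function $w:\R^3\to\mathbb H$. Its norm $|Z|$ is the least number for which
$$
|B|\leq r_0^{-0.1}|Z|,\qquad\|V_y\|_{0,\tau(y)}\leq\tau^{0.15}\omega|Z|,\qquad[w]\leq(\tau^{-0.35}+\varsigma)\,\omega|Z| \eqno(5.1)
$$
everywhere. Here $\varsigma=\omega(\lambda)^{-1/4}+r_0^{0.9}/\varrho$ for $|y|\leq4$, and $\varsigma=0$ otherwise. For $|Z|\leq1$ we put
$$
V=\omega(\lambda)^{1/2}+\sum_{m\in\Gamma}\Bigl(W_0+V_B+\sum_{y\in\cY}V_y\Bigr)(\cdot+m).
$$
At most $T^2$ points $y\in\cY$ satisfy $\tau(y)\leq T$. Hence the series converges in $C^\infty$, and
$$
\sum_y\tau(y)\|V_y\|_{0,\tau(y)}\leq\omega(\lambda)^{3/4}|Z|. \eqno(5.2)
$$
Since also $|V_B|\leq W_0$, we have $V>0$.

For a beam $a$, write $V=V^{\flat a}+V^{\sharp a}$, where $V^{\sharp a}$ collects the translates of the $V_y$ with $\tau(y)>\Lambda(y_a)$. By (5.2) and (2.2), $\nu_{y_a}(V^{\flat a})\leq\kappa$, and an increment $\dot Z$ changes $V^{\flat a}$ by at most $\kappa|\dot Z|$ in this norm. A ball of radius $\tau^{-1/2}$ meets at most $C(1+T/\tau)^{3/2}\ln^3T$ translated supports of functions $V_y$ with $T\leq\tau(y)\leq2T$. Summing over dyadic $T\geq\Lambda$ and using $\omega(\Lambda)\preceq\omega(\tau)$, we obtain
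$$
[V^{\sharp a}]\preceq\tau^{0.15}\omega|Z|\qquad\text{near }y_a. \eqno(5.3)
$$
The same implication holds with $0.1$ in place of $0.15$.

Let $U_a=U_a(V^{\flat a})$, $U=\sum_aU_a$, and $\cU=U_0+U+w$. Each ball of radius $\tau^{-1/2}$ meets at most $C\kappa^3$ beams. The residual is
$$
F=(P-V)\,\cU=\sum_a(P-V^{\flat a})U_a-\sum_aV^{\sharp a}U_a+(P-V)(U_0+w). \eqno(5.4)
$$
Let $\Gamma_+$ contain one vector from each pair $\pm m\in\Gamma\setminus\{0\}$. For $m\in\Gamma_+$ put $J(u,v)=(v'^{\,\dagger}A_ju)_{j=1}^3$. By (1.1) and the periodicity of $V$,
$$
\partial J(\cU,\cU)=d_m:=\cU'^{\,\dagger}F-F'^{\,\dagger}\cU . \eqno(5.5)
$$
We say that $Z$ has {\it error at most} $E$ if there are real fields $X_m$, $m\in\Gamma_+$, such that everywhere
$$
\varrho\,[F]\leq\omega E,\qquad\partial X_m=d_m,\qquad[X_m]\leq\tau_+^{-0.9}\omega(\tau_-)E. \eqno(5.6)
$$

\st{Theorem 5.1} {\it Let the parameters be chosen as indicated in \S\,1. Then the zero state has error at most $1/4$. If $|Z|\leq1/2$ and $Z$ has error at most $E\leq1/4$, then there is an increment $\dot Z$ with $|\dot Z|\leq E$ such that $Z+\dot Z$ has error at most $E/2$.}
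\vskip 0.2cm

We prove this in \S\,6. Starting from zero, Theorem 5.1 produces a convergent sequence of states of norm at most $1/2$ whose errors tend to zero. The corresponding functions $V$ and $\cU$ converge locally uniformly. In the limit, $V$ is smooth, positive, and $\Gamma$-periodic, and $u=e^\Psi\cU$ satisfies $Du=Vu$. By ellipticity, $u$ is smooth.

For large $r$ we have $|\cU|\leq C\tau$ and $\Psi\leq-cr^{-2}e^{\varepsilon^2r}$, which gives the required decay. Finally, in $\{|x|\leq r_0\}$ there are no beams, $|w|\leq2r_0^{-0.1}$, and $\max|U_0|\geq r_0^{-1/2}/C_*$. Thus $u\neq0$, and Theorem 1.1 follows. \hfill$\square$

\section{Proof of Theorem 5.1}

We begin with the second assertion. The symbol $\cO(\tau^\alpha)$ denotes a quantity that is $\preceq\tau^\alpha\omega E$, or a function whose local norm is so bounded. For an increment $\dot V$ of the potential, put $\dot V\circ G=\sum_a\dot V^{\sharp a}G_a$. We call $m\in\Gamma$ {\it opposite at} $y$ if $|p(y)+p(y+m)|\leq\delta\tau(y)$. In that case $m\neq0$, the values of $\tau$ at $y$ and $y+m$ are close in ratio, and by (2.2) both points are far from the origin.

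We construct complex corrections and take their real parts at the end of each step. This is legitimate because $P$, $F$, $G$, and $X_m$ are real, and all frequency sets on which we claim smallness are centrally symmetric.

Every function $\dot V_y$ constructed below has its frequencies in $\{\delta\tau(y)\leq|\eta|\leq5\tau(y)\}$, up to a negligible remainder. Consider the product of one of its translates with $G_c$, and let $\tau=\tau(y_c)$. By the choice of $K$,
$$
\begin{array}{l}
\text{if }\tau\geq K\tau(y),\text{ its frequencies lie in }B(\xi_c,\delta\tau);\\[2pt]
\text{if }\tau\leq\tau(y)/K,\text{ its frequencies lie outside }B(0,10\tau).
\end{array}\eqno(6.1)
$$
By (3.1) and (3.2), in both cases they stay at a distance of at least $\delta\tau$ from $\Sigma_2^-(y_c)$ and from the frequencies of the beams in opposite cells.

\st{Lemma 6.1} {\it There exist $w_1=\cO(\tau^{-0.9})$ and $\dot V_1$ with $\|\dot V_{1,y}\|_{0,\tau}=\cO(\tau^{0.1})$ such that $F_1=F+Pw_1-\dot V_1\circ G$ is $\cO(\tau^{0.1})$, and the following holds.

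{\rm(a)} If $m$ is opposite at $y\in\cY$ and $c\in\cN_3(y,m)$, then the mass of $\chi_yF_1$ on $B(\xi_c,\Lambda'/3)$ is $\cO(\tau^{-0.4})$.

{\rm(b)} $[X_m+J(w_1,G)+J(G,w_1)]^0=\cO(\tau^{-1.4})$ for all $m\in\Gamma_+$.}

\pf We make one correction for each $y\in\cY$ and $m\in\Gamma_+$ with $|p(y)+p(y+m)|\leq2\delta\tau$. The index $y$ of the cutoffs is omitted. Let $\Pi_\xi$ be the restriction to frequencies in $B(\xi,\Lambda')$, and let $y'\in\cY$ be a point nearest to $y+m$.

Put
$$
Y=\Pi_0(\chi X_m),\qquad M=\Pi_0(\chi F\otimes G'-G\otimes\chi F'),\qquad N=\nabla\Phi(y)+i\eta .
$$
Multiply the equation $\partial X_m=d_m$ by $\chi$. Commuting $\chi$ with $\partial$ and freezing $\nabla\Phi$ costs $\tau^{1/2}[X_m]$, and replacing $\cU$ by $G$ costs $\cO(\tau^{-1/2})$. Hence $N\cdot\widehat Y-\Theta\widehat M$ has $L^1$-norm $\cO(\tau^{-0.4})$. Add its tensor product with $I$ to $\widehat M$. For each $\eta$, apply Lemma 4.1 to $-(\widehat Y,\widehat M)$ and six beams $c$ centered at $y'$. This gives functions $t_c=\cO(\tau^{-0.9})$ with frequencies in $B(0,\Lambda')$. Put $w_{y,m}=\chi'\sum_ct_c/\gamma_c'$. Since $p(y)-i\xi_c$ differs from $\nabla\Phi(y)-\zeta_c$ by at most $C\tau^{1/2}$,
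$$
Pw_{y,m}=\chi'\sum_c\frac1{\gamma'_c}\,A(y',\nabla\Phi(y)+\nabla-\zeta_c)\,t_c+\cO(\tau^{-0.4}). \eqno(6.2)
$$

When these expressions are multiplied by $G'$, Lemma 3.2(i) shows that only the products of $1/\gamma_c'$ with $G_c'$ reach low frequencies. Also $\chi'\chi=\chi$. Put $H=\chi F+Pw_{y,m}$ and $\widetilde H=\chi F'$. The two equations of Lemma 4.1 now say that, on $B(0,2\Lambda'/3)$,
$$
\chi X_m+J(w_{y,m},G)\ \text{ has mass }\ \cO(\tau^{-1.4}), \eqno(6.3)
$$
$$
H\otimes G'-G\otimes\widetilde H\ \text{ has mass }\ \cO(\tau^{-0.4}). \eqno(6.4)
$$

Relation (6.4) allows a single scalar potential to act correctly in both cells. Let $R=\sum\theta_a^\vee/\gamma_a$ and $\widetilde R=\sum\theta_c^\vee/\gamma_c'$, where the sums run over four beams as at the beginning of \S\,4, centered at $y$ and at $y'$, respectively. Put
$$
H_*=\sum_{c\in\cN_4(y,m)}\Pi_{\xi_c}H,\qquad\widetilde H_*=\sum_{a\in\cN_4(y,0)}\Pi_{\xi_a}\widetilde H,\qquad M_*=\Pi_0(H\otimes G'),
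$$
$$
v_{y,m}=\chi''\bigl(\langle R,H_*\rangle+\langle\widetilde R,\widetilde H_*\rangle-\langle R\otimes\widetilde R,M_*\rangle\bigr). \eqno(6.5)
$$
Then $\|v_{y,m}\|_{0,\tau}=\cO(\tau^{0.1})$. Up to a negligible remainder, the frequencies of $v_{y,m}$ lie within $2\Lambda'$ of the sums $\xi_a+\xi_c$ with $a\in\cN_4(y,0)$, $c\in\cN_4(y,m)$. By (3.2), they lie in the annulus required for (6.1).

Consider $v_{y,m}G$ on the balls $B(\xi_c,\Lambda'/2)$, $c\in\cN_4(y,m)$. By Lemma 3.2(i), only those terms contribute in which the two frequencies belonging to the first cell cancel. The first term of (6.5) therefore yields $\sum_a\langle\theta_a^\vee,H_*\rangle\theta_a=H_*$. The other two yield the contraction with $\widetilde R$ of the low frequency part of $G\otimes\widetilde H_*-M_*$, which is $\cO(\tau^{-0.4})$ there by (6.4). So $H-v_{y,m}G$ has mass $\cO(\tau^{-0.4})$ on these balls. In the same way, $\widetilde H-v_{y,m}G'$ has mass $\cO(\tau^{-0.4})$ on the balls $B(\xi_a,\Lambda'/2)$, $a\in\cN_4(y,0)$: now the second term of (6.5) yields $\widetilde H_*$, while the first and the third cancel.

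Let $w_1=\sum w_{y,m}$ and $\dot V_{1,y}=\sum_mv_{y,m}$. Near a point where $m$ is opposite, all elements of the partition of unity have been used, for whichever of $\pm m$ belongs to $\Gamma_+$. Hence (a) and (b) follow by summation, provided that the corrections made for other pairs of cells do not interfere.

For the functions $w_{y,m}$, this follows from (6.2) and the separation of distinct frequencies. For potentials whose scale differs by a factor of at least $K$, it follows from (6.1). Finally, suppose that a potential of comparable scale, with frequency near $\xi_{a_1}+\xi_{c_1}$, takes $\xi_a$ close to $\xi_c$, where $a$ and $c$ belong to the two cells under consideration. By Lemma 3.2(i), $\{a_1,c_1\}=\{\bar a,c\}$, so this potential was made for the same pair of cells. \epf

For $y\in\cY$ with $|y|>3$, let ${\mathcal R}(y)$ be the union of the $\Lambda$-neighborhood of $\Sigma_1^-(y)$ and the balls $B(\xi_c,\kappa^4\Lambda)$, where $c\in\cN_2(y,m)$ and $m$ is opposite at $y$. For $|y|\leq3$, put ${\mathcal R}(y)=\emptyset$.

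\st{Lemma 6.2} {\it There exists $\dot V_2$ with $\|\dot V_{2,y}\|_{0,\tau}=\cO(\tau^{0.1})$ such that $F_2=F_1-\dot V_2\circ G$ is $\cO(\tau^{0.1})$ and the mass of $\chi_yF_2$ on ${\mathcal R}(y)$ is $\cO(\tau^{-0.4})$ for every $y\in\cY$.}

\pf Consider the part of $\chi_yF_1$ with frequencies within $\kappa\Lambda$ of $\Sigma_2^-(y)$. Suppose such a frequency lies in $B(\xi_c,\Lambda'/4)$, where $c\in\cN_3(y,m)$. Then $m$ is opposite at $y$, by Lemma 3.2(ii) and (3.1). By Lemma 6.1(a), the total mass of these frequencies is $\cO(\tau^{-0.4})$.

Split the remaining frequencies into sets of diameter at most $\Lambda$. Let $F_\xi$ be the corresponding pieces of $\chi_yF_1$, labeled by a point $\xi$ of each set. For each $\xi$, Lemma 3.2(iii) provides four beams $a$ of the types $(j,l)$, $j\leq2$. Put
$$
\dot V_{2,y}=\chi'_y\sum_\xi\sum_a\langle\theta_a^\vee,F_\xi\rangle/\gamma_a .
$$
By (3.1), its frequencies lie in the annulus required for (6.1).

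The products of the terms with their own beams $G_a$ add up to $\chi'_y\sum F_\xi$. If $\chi_{y_0}\chi_y'\neq0$, then $\Sigma_1^-(y_0)$ lies within $C\tau^{1/2}$ of $\Sigma_2^-(y)$. Hence, after summation over $y$, these products cancel $\chi_{y_0}F_1$ on the first part of ${\mathcal R}(y_0)$, up to $\cO(\tau^{-0.4})$. They do not reach the second part, where Lemma 6.1(a) applies.

Every other product has negligible mass on ${\mathcal R}(y_0)$. If the scales differ by a factor of at least $K$, this follows from (6.1). Otherwise it follows from Lemma 3.2(iii), because ${\mathcal R}(y_0)$ lies within $C\kappa^4\Lambda$ of the circles that occur there. \epf

{\it The remaining corrections.} Split $\chi_yF_2=\chi'_y\chi_yF_2$ according to the frequencies of $\chi_yF_2$. The part on ${\mathcal R}(y)$ is left as an error. The frequencies outside ${\mathcal R}(y)$ that lie within $\Lambda$ of $\Sigma(y)$ are within $\Lambda$ of favorable points, by Lemma 2.2. We divide them into sets of diameter $\Lambda$ and apply Lemma 3.1(b). To the rest we apply the multiplier $A(y,p(y)+i\eta)^{-1}$, followed by multiplication by $\chi'_y$. By (2.3), this multiplier is $\preceq(\tau+|\eta|)^{-1}$, so the cutoff and the freezing of coefficients cause a relative error $\preceq\tau^{-1/2}$. Summing over $y$ and changing the sign, we obtain a function $w_2$ with
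$$
w_2=\cO(\tau^{-0.4}),\qquad Pw_2+\sum_y\chi_yF_2=\cO(\tau^{-0.4}). \eqno(6.6)
$$
Up to a negligible remainder, the piece of $w_2$ made at $y$ has no frequencies in the balls $B(\xi_c,\kappa^3\Lambda)$ with $c\in\cN_2(y,m)$ and $m$ opposite at $y$.

The function $-(1-\sum\chi_y)F_2$ is supported in $\{|x|\leq2\}$, and its local norm is at most $\lambda\,\omega(\lambda)E/\varrho$. Lemma 4.4 assigns to it $w_3$, $\dot B$, and $b$. Let
$$
\dot Z=\bigl(\dot B,\ (\dot V_{1,y}+\dot V_{2,y}),\ \dot w\bigr),\qquad\dot w=w_1+w_2+w_3 .
$$
Comparison with (5.1) gives $|\dot Z|\leq E$. Below, dots denote increments, and the superscript $+$ marks the objects attached to $Z+\dot Z$.
\vskip 0.2cm

{\it The new residual.} By (5.4) and Lemma 3.1(a), up to a negligible multiple of $E$ supported on the beams,
\begin{align*}
F^+={}&\bigl(F_2+Pw_2+(P-W_0)w_3-V_{\dot B}U_0\bigr)-(V\dot w-W_0w_3)\\
&-\dot Vw^+-(\dot V-V_{\dot B})U_0-\sum_a\dot V^{\sharp a}(U_a-G_a)-\sum_a(V^+)^{\sharp a}\dot U_a .
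\end{align*}
Write $F^+=F^*+r_0^{1/2}W_0U_0b$. The last two sums are $\cO(\tau^{-0.4})$, by Lemma 3.1(a) and (5.3). For $|y|>4$ we have $[V]\leq\kappa$ and $[\dot V]\leq\kappa E$, so (6.6) and (5.1) give $F^*=\cO(\tau^{-0.35})$ there.

For $|y|\leq4$, (5.2) gives $[V-W_0-V_B]\leq C\omega(\lambda)^{1/2}$ and $[\dot V-V_{\dot B}]\leq C\omega(\lambda)^{3/4}E$. Also $\varrho[V_B]\leq C_*r_0^{0.4}$ and $\varrho[V_{\dot B}]\leq C_*r_0^{1/2}E$. Together with (4.4), (5.1), and Lemma 4.4, this shows that $\varrho[F^*]\leq\omega E/4$ everywhere, and that
$$
\varrho\,[F^*]\leq(\varrho+r_0^{1/4})E\qquad\text{for }|y|\leq1. \eqno(6.7)
$$

To estimate $b$, integrate (1.1) over $\R^3$ with $u=v=e^\Psi\cU^+$:
$$
\int e^{2\Psi}\bigl((\cU^+)^\dagger F^+-(F^+)^\dagger\cU^+\bigr)\,dx=0 .
$$
The term containing $b$ contributes $r_0^{3/2}\bigl(2b\int W|u_0|^2dz+o(|b|)\bigr)$ as $r_0\to0$. For $|x|\leq1$ we have $|\cU^+|\leq C_*r_0^{-1/2}$ and $e^\Psi\leq C_*(r_0/\varrho)^\lambda$, so by (6.7) the contribution of $F^*$ from this ball is at most $C_*r_0^{7/4}E$. Its contribution from the exterior is at most $C_*r_0^{2\lambda}E$. Therefore $|b|\leq C_*r_0^{1/4}E$. Since $\varrho[r_0^{1/2}W_0U_0b]\leq C_*|b|$, for small $r_0$ we obtain
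$$
\varrho\,[F^+]\leq\omega E/2 . \eqno(6.8)
$$

{\it The new fields.} Fix $m\in\Gamma_+$ and put
$$
X=X_m+J(\cU^+,\cU^+)-J(\cU,\cU).
$$
By (5.5) and (6.8), $\partial X=d_m^+$ and $[\partial X]\preceq\omega(\tau_-)E$.

First consider the terms $Y=J(U_a^+,U_c^+)-J(U_a,U_c)$ in $X$. Let $\xi=\xi_a+\xi_c$. By (3.2), $|\nabla\Phi+i\xi|\geq c\tau_+$ on the support of $Y$, and $|\xi|\geq\delta\tau_+$ where $|\nabla\Phi|\leq\delta\tau_+$. By (1.1),
$$
\partial J(U_a,U_c)=(V^{\flat a}-V^{\flat c})\,U_c'^{\,\dagger}U_a+U_c'^{\,\dagger}(P-V^{\flat a})U_a-\bigl((P-V^{\flat c})U_c\bigr)'^{\,\dagger}U_a .
$$
The difference $V^{\flat a}-V^{\flat c}$ contains only those $V_y$ for which $\tau(y)$ lies between $\Lambda(y_a)$ and $\Lambda(y_c)$. So Lemma 3.1(a) and the summation leading to (5.3) give
$$
\|Y\|_{\xi,8\Lambda}\preceq E,\qquad\|\partial Y\|_{\xi,8\Lambda}\preceq\tau_+^{0.15}\omega(\tau_-)E .
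$$
Using Lemma 4.2(b), we replace each $Y$ by a field with the same image under $\partial$ and with $\|\cdot\|_{\xi,16\Lambda}\preceq\tau_+^{-0.85}\omega(\tau_-)E$. These fields make a negligible contribution to $[X]^0$.

Apart from $X_m$, each of the other terms of $X$ either contains a factor $\dot w$ or is a product of $\dot U$ with $U_0+w$. Hence, after the replacement, $[X]\preceq\omega(\tau_-)E$. We estimate $[X]^0$ term by term:

1) $X_m$ together with the products of $w_1$ and $U^+$ gives $\cO(\tau^{-1.4})$, by Lemmas 6.1(b) and 3.1(a);

2) the products of $w_2$ and $U^+$ give a negligible amount, by the remark after (6.6);

3) the products of $\dot w$ with $w$ or $w^+$ carry an extra factor $\omega$;

4) the products of $\dot U$ and $w$ are $\cO(\tau^{-1.35})$.

The functions $w_3$ and $U_0$ do not contribute, by (2.2). Now Lemma 4.2(a) yields a real field $X_m^+$ with $\partial X_m^+=d_m^+$ and $[X_m^+]\preceq\tau_+^{-1}\omega(\tau_-)E$. For large $\lambda$ this is at most $\tau_+^{-0.9}\omega(\tau_-)E/2$. Together with (6.8), this proves the second assertion.
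\vskip 0.2cm

{\it The zero state.} Here $V^{\flat a}=V$ for all $a$. By (5.4), (4.4), and Lemma 3.1(a), $\varrho[F]\leq\omega/4$. Start with $X=J(\cU,\cU)$. Lemma 4.2(b) replaces each $J(U_a,U_c)$ by a field of norm $\preceq\tau_+^{-1}\omega(\tau_-)$. The terms containing $U_0$ are supported near $0$ and $-m$, where $[X]^0=0$ and, by (2.2), $1\preceq\omega(\tau_-)$. Lemma 4.2(a) therefore gives fields $X_m$ with $\partial X_m=d_m$ and $[X_m]\preceq\tau_+^{-1}\omega(\tau_-)$, so that (5.6) holds with $E=1/4$. This completes the proof of Theorem 5.1. \hfill$\square$

\end{document}
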